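# Non-differentiable minimal circles and Denjoy circles of smooth twist maps, for every irrational rotation number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational α we construct a C^∞ exact symplectic twist map with an invariant circle that is not differentiable and on which the map is conjugate to the rotation by α. This answers a question of Arnaud and of Fayad and Krikorian in every class C^r, r ≤ ∞. The only previous examples were C¹. The same method gives a C^∞ twist map with a Denjoy invariant circle of any prescribed irrational rotation number.

## 1. Introduction

Let 𝕋 = ℝ/ℤ. For φ: 𝕋 → ℝ of mean zero, consider the exact symplectic twist map

$$f_\varphi(x,y)=(x+y,\;y+\varphi(x+y)).$$

By Birkhoff's theorem, an essential invariant circle of such a map is a Lipschitz graph. Mather asked whether an irrational invariant circle of a C^r twist map can fail to be C¹, and whether, for r ≥ 3, it can have a wandering interval [MY, §3.1]. Arnaud [A1] asked whether a circle with *minimal* dynamics can be non-differentiable. Fayad and Krikorian [FK, Question 26] asked for a minimal, non-C¹ circle of a twist map of class C^r, r ≥ 2, or real-analytic.

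The best previous results are the following.

* Herman [H1] constructed C^{3−ε} maps with Denjoy circles of any irrational rotation number.
* Arnaud constructed non-differentiable Denjoy circles for C¹ maps [A1] and for C² maps [A2].
* Avila and Fayad [AF] constructed a non-differentiable minimal circle for a C¹ map.
* Wang [W1, W2] recently constructed C^∞ maps with non-differentiable Denjoy circles. His rotation numbers are special: a null set of numbers with unbounded partial quotients, and a further family containing Liouville numbers. His singularities lie inside the wandering intervals, and he lists the minimal case as open.

We settle the minimal case, and we remove all arithmetic restrictions in the Denjoy case.

**Theorem 1.** For every irrational α there is φ ∈ C^∞(𝕋) of mean zero such that f_φ has an invariant graph Γ with the following properties. The restriction of f_φ to Γ is topologically conjugate to the rotation by α, and Γ is non-differentiable at every point of a dense orbit.

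**Theorem 2.** For every irrational α there is φ ∈ C^∞(𝕋) of mean zero such that f_φ has an invariant graph with rotation number α and a wandering interval.

Write ‖·‖ for the distance to the nearest integer.

**Addendum.** In both theorems φ can be taken in a Gevrey class whose order does not depend on α. If γ ≥ 1 and ‖qα‖ ≤ q^{−γ} for infinitely many q, then φ can also be taken arbitrarily small in C^r for any given r < 2γ+1. In particular, it can be taken small in C^{3−ε} for every α, and small in C^∞ for every Liouville α.

These last two statements are sharp. An invariant circle with a given irrational rotation number is unique. For smooth φ it is smooth if α has constant type and φ is C³-small [H2]. By KAM theory, the same holds if α is Diophantine and φ is C^∞-small. The real-analytic problems are not solved here.

**Method.** As in the Anosov–Katok method [AK], we modify a smooth conjugacy h infinitely many times, but α stays fixed. The linearized invariance equation is that of a chain of resistors with resistances 1/(h′(θ)h′(θ+α)). This form is familiar from the Lagrangian proof of the KAM theorem [LM].

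An orbit segment along which h′ becomes extremely small has enormous resistance. We call it a *gate*. We can reparametrize h differently at the two ends of a gate and solve the old equation exactly in between. The twist map then changes only at the two ends, and by an extremely small amount.

We use gates to build exponentially narrower gates at polynomial cost. This is done by a finite chain of surgeries when α is far from rationals at the current scale, and by a passage near a saddle when it is close to one. At every stage the gates are also used either to bend the circle or to keep a fixed interval wandering for longer.

## 2. Notation and derivative bounds

Fix an irrational α. The constants C, c > 0 and those in O(·) are absolute and may change from line to line. Numbered constants stay fixed.

We use Herman's observation [H1]. Let g be an increasing lift of a circle homeomorphism, and suppose that φ = g + g⁻¹ − 2 id is smooth. Then φ has mean zero, and f_φ preserves the graph of g − id and acts on it as g. Since g and g⁻¹ are increasing, both are Lipschitz with constant sup(2+φ′).

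A *hull* is a smooth h: ℝ → ℝ with h′ > 0 and h(θ+1) = h(θ)+1. Put g_h(x) = h(h⁻¹(x)+α) and F_h = g_h + g_h⁻¹, so that

$$F_h(h(\theta))=h(\theta+\alpha)+h(\theta-\alpha).\tag{1}$$

We shall construct hulls h_j which degenerate while F_{h_j} converges in C^∞.

For Λ ≥ 2, a smooth map f between open subsets of Banach spaces has *complexity* ≤ Λ if

$$\|D^rf\|\le \Lambda^{r+1}r!^2\qquad(r\ge0).$$

For B > 0, a positive function u of one variable is *B-tame* if

$$|D^ru|\le B^r r!^2\,u\qquad(r\ge1).$$

In particular |(log u)′| ≤ B. Both conditions, and the rules below, are pointwise. All bump functions are built from e^{−1/t}, so they have complexity ≤ C before rescaling.

**Lemma 1.**

(a) Sums, products, compositions and first derivatives of maps of complexity ≤ Λ have complexity ≤ Λ^C. A product may be any bilinear map of norm ≤ Λ. The same bound holds for 1/f and log f if f ≥ 1/Λ. Averaging does not increase complexity.

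(b) Let Φ have complexity ≤ Λ. Let z(y) be a smooth solution of Φ(y,z) = 0 along which ‖z‖ ≤ Λ and ‖(∂_zΦ)⁻¹‖ ≤ Λ. Then z has complexity ≤ Λ^C.

(c) If a vector field on a subinterval of (−3,3) has complexity ≤ Λ, then its flow for times |t| ≤ 1 has complexity ≤ exp(Λ^C), jointly in time and position.

(d) Positive linear combinations of B-tame functions are B-tame, and a product of m of them is mB-tame. If u is Λ-tame and f has complexity ≤ Λ, then u∘f is Λ^C-tame. A function f ≥ 1/Λ of complexity ≤ Λ is Λ³-tame.

*Proof.* Put |f|_r = ‖D^r f‖/r!². Faà di Bruno's formula and the inequality k! r₁!⋯r_k! ≤ (r₁+⋯+r_k)!, valid for r_i ≥ 1, give

$$|f\circ g|_r\le\sum_{k\ge1}|f|_k\sum_{r_1+\dots+r_k=r}|g|_{r_1}\cdots|g|_{r_k}.$$

Together with Leibniz's rule this gives (a) and (d).

For (b), differentiate Φ(y,z(y)) = 0 and isolate the term k = 1. The series Σ_{r≥1}|(id,z)|_r X^r is then majorized by the solution Y(X), Y(0) = 0, of

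$$Y=\Lambda^3X+\sum_{k\ge2}\Lambda^{k+2}Y^k .$$

This solution is holomorphic and bounded by 1 for |X| ≤ Λ^{−C}.

For (c), apply (b) to the equation z(λ) = s + t∫₀^λ v(z) in C([0,1]), and bound the inverse by Gronwall's inequality. ∎

## 3. Gates and surgery

Fix a hull h and a scale 0 < σ ≤ 1. The *floors* are the intervals J_k(σ) = kα + (−2σ,2σ), taken modulo 1. Put

$$x_k(s)=h(k\alpha+\sigma s),\qquad u_k=h'(k\alpha),\qquad R_k=\frac1{u_ku_{k+1}},\qquad R[a,b]=\sum_{a\le k<b}R_k .$$

The constants in the next lemma depend neither on b − a nor on the numbers u_k.

**Lemma 2.** There is η₀ > 0 with the following property. Suppose h′ is (η/σ)-tame on J_k(σ) for a ≤ k ≤ b, where η ≤ η₀. Then there are smooth functions S_k: (−2,2)² → (−2,2) with S_a(s,t) = s, S_b(s,t) = t and S_k(s,s) = s, such that y_k = x_k(S_k(s,t)) satisfies

$$y_{k+1}+y_{k-1}=F_h(y_k)\qquad(a<k<b).\tag{2}$$

Put p_k = R[a,k]/R[a,b], P(s,t) = y_{a+1} − x_{a+1}(s) and Q(s,t) = x_{b−1}(t) − y_{b−1}. Then

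$$\partial_sS_k=(1-p_k)U_k,\qquad \partial_tS_k=p_kV_k,\tag{3}$$

$$P=\frac{\sigma(t-s)\,U}{u_aR[a,b]},\qquad Q=\frac{\sigma(t-s)\,V}{u_bR[a,b]},\tag{4}$$

where U_k, V_k, U, V have complexity ≤ C, equal 1+O(η), and lie in [1/2,2]. Moreover

$$x_a'(s)\,\partial_tP=-x_b'(t)\,\partial_sQ.\tag{5}$$

*Proof.* Define the symmetric functions

$$\mu_k(y,z)=\log\int_0^1\frac{x_k'(y+\lambda(z-y))}{\sigma u_k}\,d\lambda .$$

They have complexity ≤ C and C² norm O(η). Write y_k = x_k(s_k) and d_k = s_{k+1} − s_k. By (1), equation (2) is equivalent to

$$u_{k+1}e^{\mu_{k+1}(s_k,s_{k+1})}d_k=u_{k-1}e^{\mu_{k-1}(s_{k-1},s_k)}d_{k-1}.$$

These equations say exactly that (d_k) is a multiple of (R_k e^{γ_k}), where

$$\gamma_k=-(\mu_k+\mu_{k+1})(s_k,s_{k+1})+\sum_{a<i\le k}\big[\mu_i(s_i,s_{i+1})-\mu_i(s_i,s_{i-1})\big].$$

Give sequences **s** = (s_a,…,s_b) the norm max|s_k| + Σ|d_k|. Let Ω be the convex set where max|s_k| < 2 and Σ|d_k| < 4. The i-th bracket above equals (s_{i+1} − s_{i−1})ν_i, where ν_i is an average of ∂₂μ_i. The sum is therefore the pairing of a linear map into ℓ¹, of norm ≤ 2, with a map into ℓ^∞ of complexity ≤ C and C¹ norm O(η). So γ: Ω → ℓ^∞ has complexity ≤ C and C¹ norm O(η).

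The boundary value problem becomes

$$s_k=s+(t-s)\Pi_k(\mathbf s),\qquad \Pi_k=\frac{\sum_{a\le i<k}R_ie^{\gamma_i}}{\sum_{a\le i<b}R_ie^{\gamma_i}} .$$

The linear map (z_i) ↦ (Σ_{i<k}R_i z_i/R[a,b])_k has norm ≤ 2 from ℓ^∞ to our sequence space. Hence Π has complexity ≤ C and ‖DΠ‖ = O(η). For small η₀ the right side is a contraction of the compact convex set of monotone sequences from s to t. Its fixed point (S_k) is smooth in (s,t), and has complexity ≤ C by Lemma 1(b).

For a < k < b, both Π_k/p_k and (1−Π_k)/(1−p_k) are quotients of two averages of the e^{γ_i}. As functions of (s,t) they have complexity ≤ C and are O(η)-close to 1 in C¹. Differentiating S_k = s + (t−s)Π_k in t, and S_k = t + (s−t)(1−Π_k) in s, gives (3). Formula (4) follows from P = σu_{a+1}e^{μ_{a+1}}d_a and Q = σu_{b−1}e^{μ_{b−1}}d_{b−1}.

Finally, ∂_s y_k and ∂_t y_k both solve the linearization of (2). So ∂_s y_k ∂_t y_{k+1} − ∂_s y_{k+1} ∂_t y_k is independent of k. Its values at k = a and k = b−1 are the two sides of (5). ∎

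**Definition.** An integer interval [a,b] is a *(σ,Λ,τ)-gate* for h if:

* h′ is (η₀/σ)-tame on J_k(σ) for a ≤ k ≤ b;
* u_a, u_b ≥ 1/Λ;
* u_k, u_{k+1} ≤ τ for some a ≤ k < b.

Such a k is called a *neck*. A gate satisfies R[a,b] ≥ τ⁻², and it remains a gate at every smaller scale.

Let 𝒟 be the group of smooth diffeomorphisms of ℝ that equal the identity outside [−1,1]. A *chain* at scale σ consists of integers n₀ < ⋯ < n_m, called nodes, and diffeomorphisms ξ₀,…,ξ_m compactly supported in (−2,2). For each i we require that ξ_i = ξ_{i+1} or that [n_i,n_{i+1}] be a gate at scale σ. We use two kinds of chain.

* *Open:* ξ₀ = ξ_m = id, and the floors J_k(σ), n₀ ≤ k ≤ n_m, are disjoint.
* *Closed:* n_m = n₀+q with qα ≡ σδ mod 1 and |δ| < 1/8, and the floors J_k(σ), n₀ ≤ k < n_m, are disjoint. Moreover ξ₀ = ξ ∈ 𝒟 and ξ_m = ξ⁺, where ξ⁺(s) = ξ(s+δ) − δ.

*Surgery* along a chain replaces h by h̃ = h∘Ψ, where

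$$\Psi(k\alpha+\sigma s)=k\alpha+\sigma S_k(\xi_i(s),\xi_{i+1}(s))\qquad(n_i\le k\le n_{i+1}).$$

The map Ψ commutes with integer translations and is the identity off these floors. Here S_k belongs to the interval [n_i,n_{i+1}]. When ξ_i = ξ_{i+1} we use only the rule S_k(s,s) = s. In a closed chain the definitions on the first and last floors agree.

**Lemma 3.**

(a) h̃ is a hull and |Ψ − id| ≤ 4σ. If [n_i,n_{i+1}] satisfies the hypothesis of Lemma 2, then on that interval

$$\tilde h'(k\alpha+\sigma s)=(1+O(\eta))\,u_k\big[(1-p_k)\xi_i'(s)+p_k\xi_{i+1}'(s)\big],\tag{6}$$

$$\sum_{n_i\le k<n_{i+1}}\frac1{\tilde h'(k\alpha+\sigma s)\,\tilde h'((k+1)\alpha+\sigma s)}=(1+O(\eta))\frac{R[n_i,n_{i+1}]}{\xi_i'(s)\,\xi_{i+1}'(s)}.\tag{7}$$

(b) Let σ ≥ 1/Λ, 0 < κ ≤ 1 and n_i ≤ k ≤ n_{i+1}, and let h′ be Λ-tame on J_k(σ). Suppose the derivatives of t ↦ ξ_i(κt) and t ↦ ξ_{i+1}(κt) are Λ-tame and at most Λ at t = s/κ. Then h̃′ is (Λ^C/κ)-tame at kα + σs.

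(c) F_{h̃} − F_h is the sum of two periodic terms for each i with ψ_i := ξ_{i+1}∘ξ_i⁻¹ ≠ id. They are

$$P(s,\psi_i(s))\ \text{ at }x_{n_i}(s),\qquad -Q(\psi_i^{-1}(t),t)\ \text{ at }x_{n_{i+1}}(t),\tag{8}$$

each extended by zero. If these intervals are (σ,Λ,τ)-gates, σ ≥ 1/Λ, and all ψ_i^{±1} have complexity ≤ Λ on (−2,2), then τ⁻²(F_{h̃} − F_h) has complexity ≤ Λ^C.

*Proof.* On a gate, (3) gives

$$\tilde h'(k\alpha+\sigma s)=h'(k\alpha+\sigma S_k)\big[(1-p_k)U_k\xi_i'+p_kV_k\xi_{i+1}'\big]>0 .$$

When ξ_i = ξ_{i+1}, the bracket is replaced by ξ_i′. Since Ψ is the identity near the ends of each floor, h̃ is a hull. This formula gives (6). It also gives (b), by Lemma 1(d) applied in the variable t = s/κ.

If w_k = (1−p_k)w + p_k w′, then Σ R_k/(w_k w_{k+1}) = R[n_i,n_{i+1}]/(ww′), by telescoping 1/w_k − 1/w_{k+1}. This gives (7).

For (c), write

$$(F_{\tilde h}-F_h)(\tilde h(\theta))=\big[\tilde h(\theta+\alpha)-g_h(\tilde h(\theta))\big]+\big[\tilde h(\theta-\alpha)-g_h^{-1}(\tilde h(\theta))\big].$$

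Consider a step from θ to θ+α. If it does not join consecutive floors of the chain, then Ψ fixes both ends. If it lies in an interval with ξ_i = ξ_{i+1}, then Ψ moves both ends equally. In either case the brackets belonging to this step vanish. At the interior floors of a gate the two brackets cancel, by (2). What remains is (8).

At most two terms are nonzero at any point. The prefactors in (4) are at most Λτ². At an end n of a gate we have σu_n ≥ Λ⁻², so x_n⁻¹ has complexity ≤ Λ^C. The bound follows. ∎

## 4. Passing near a saddle

In a closed chain δ may be arbitrarily small, and we need bounds on the change of F that do not depend on δ. For ξ ∈ 𝒟 put

$$\Xi(t)=\xi(\delta t),\qquad G(s)=\xi(\xi^{-1}(s)+\delta).$$

Then ξ⁺∘ξ⁻¹ = G − δ.

**Lemma 4.** There is C₀ with the following property. Let K ≥ C₀, Λ = exp(K^{C₀}), 0 < |δ| ≤ 1/Λ and M = ⌊|δ|^{−1/2}⌋.

(a) There is ξ ∈ 𝒟 with ξ(s) = s/|δ| for |s| ≤ |δ|/8, such that G^{±1} have complexity ≤ Λ on (−2,2).

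(b) Let H have complexity ≤ K on (−3/2,3/2)³, with ∂₁H(0) = ∂₃H(0) = 1. Then there is ξ ∈ 𝒟 such that H(G⁻¹(s),s,G(s)) has complexity ≤ Λ on (−5/4,5/4), and

$$\xi'\ge w/K,\qquad \xi'(i\delta)=(1+O(1/K))\,wK^{|i-1/2|-1/2}\quad(-M\le i\le M+1).\tag{9}$$

Here w depends only on K and |δ|, and 1 ≤ wK^M ≤ 1/|δ|.

In both cases |Ξ′| is Λ-tame and at most Λ.

*Proof.* Conjugating by s ↦ −s and replacing H(·) by −H(−·), we may assume δ > 0. We first prove (b).

*Step 1: an exact solution near the saddle.* Write

$$H(s_-,s,s_+)=H(0)+s_-+s_++\partial_2H(0)\,s+\mathcal N(s_-,s,s_+),$$

where 𝒩 vanishes to second order at 0. Put λ = log K and ℓ = K^{−C′}, with a large absolute constant C′ chosen below. Define

$$e(t)=\varepsilon\sinh\lambda t,\qquad \omega(t)=\varepsilon\cosh\lambda t,$$

where ε is determined by ω(M+2) = ℓ. Let χ be a cutoff of complexity ≤ C, equal to 1 for |t| ≤ M+2 and to 0 for |t| ≥ M+3.

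Let E be the space of sequences (z_n), n ∈ ℤ, with norm sup|z_n|/ω(n). For |t| < 2 and ‖z‖ < 1, put y_n = e(t+n) + z_n and

$$\mathcal A(t,z)_n=\frac1{K-K^{-1}}\sum_mK^{-|n-m|}\chi(t+m)\,\mathcal N(y_{m-1},y_m,y_{m+1}).$$

Only the indices |m| ≤ M+5 contribute. By Taylor's formula, 𝒩 is a quadratic form whose coefficients are functions of complexity ≤ K^C. Thus χ(t+m)𝒩(y_{m−1},y_m,y_{m+1})/ω(m)² has complexity ≤ K^C in (t,z). Also

$$K^{-|n-m|}\omega(m)\le\omega(n),\qquad \sum_{|m|\le M+5}\omega(m)\le CK^3\ell .$$

Therefore 𝒜/ℓ has complexity ≤ K^C as a map into E, with C independent of C′ ≥ 7. Fix C′ so large that the C¹ norm of 𝒜 is at most K⁻⁵.

There is then a unique fixed point z(t) in the unit ball. It has complexity ≤ K^C and C¹ norm O(K⁻⁵). The shift has norm ≤ K on E, so uniqueness gives z_{n+1}(t) = z_n(t+1). Hence y(t+n) = e(t+n) + z_n(t) defines a smooth function on ℝ. Its derivative is K^C-tame, and

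$$y=e+O(\omega/K),\qquad y'=(1+O(1/K))\lambda\omega .\tag{10}$$

For |t| ≤ M+2 it satisfies

$$y(t+1)+y(t-1)-(K+K^{-1})y(t)=-\mathcal N(y(t-1),y(t),y(t+1)).$$

On that range, therefore,

$$H(y(t-1),y(t),y(t+1))=H(0)+(\partial_2H(0)+K+K^{-1})\,y(t).\tag{11}$$

*Step 2: joining it to a translation.* Let v₀ = y′∘y⁻¹. By (10), v₀(s) ≥ λ max(ε/2, |s|/4), and v₀ has complexity ≤ K^C where ℓK⁻⁵ ≤ |s| ≤ ℓ/2. Take a cutoff β equal to 1 on [−ℓ/4,ℓ/4] and supported in (−ℓ/2,ℓ/2). Put

$$v=\beta v_0+(1-\beta)\delta .$$

Let Ξ solve Ξ′ = v(Ξ) with Ξ(1/2) = y(0). Then Ξ(t+1/2) = y(t) for |t| ≤ M+1.

Since v ≥ δ for |s| ≥ ℓ/4, the travel time between y(0) and either of ±1 is at most

$$M+2+(1-\ell/4)/\delta\le 1/\delta-1 .$$

We slow the field down on 1/2 ≤ ±s ≤ 1, replacing δ by δ/(1+k_±β₁(|s|)). Here β₁ ≥ 0 is a fixed bump of integral 1 supported in (1/2,1). This adds k_±/δ to the travel times. For suitable k_± ∈ [0,1] we get Ξ(±1/δ) = ±1. Then ξ(s) = Ξ(s/δ) belongs to 𝒟, and G is the time-one map of v.

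*Step 3: estimates.* If s = y(t) with |t| ≤ M, then G^{±1}(s) = y(t±1). By (11), H(G⁻¹(s),s,G(s)) is affine there.

If s lies outside y([−M+1,M−1]), its trajectory for times in [−1,1] stays in the region |s| ≥ ℓK⁻⁵. There v has complexity ≤ K^C, so Lemma 1(c) gives the bound exp(K^C). These two ranges cover all s.

In the first range Ξ′ is a translate of y′, so it is K^C-tame. In the second, let X be the flow of v. Then

$$\Xi'(t_1+t)=\partial_sX(t,\Xi(t_1))\,\Xi'(t_1),$$

so Ξ′ is exp(K^C)-tame there. Also Ξ′ ≤ sup v ≤ 1.

Put w = λεK^{1/2}/(2δ). Then wK^M is comparable to λℓK^{−3/2}/δ, so it lies in [1,1/δ]. Formula (9) follows from (10) and from v ≥ min(λε/2, δ/C). This proves (b) for large C₀.

For (a), carry out Step 2 with v₀ = 1, ℓ = 1/2 and Ξ(0) = 0. The travel times before slowing down are at most 1/8 + 7/(8δ) < 1/δ. Now v has complexity ≤ C everywhere, and the flow estimates of Step 3 apply at every point. ∎

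## 5. Making a narrower gate

For K ≥ 2 and M ≥ 1 there is ψ = ψ_{K,M} ∈ 𝒟, supported in [−1/4,1/4], such that

$$\psi(0)=0,\qquad \psi'(0)=1/K,\qquad 1/K\le\psi'\le1+1/M,$$

and ψ^{±1} have complexity ≤ (KM)^C on (−2,2). Indeed, take

$$\psi'(s)=1-(1-1/K)\big(\beta(s/\varepsilon)-\varepsilon\beta_1(s)\big),\qquad \varepsilon=1/(CM).$$

Here 0 ≤ β ≤ 1 is an even bump with β(0) = 1. The bump β₁ ≥ 0 is even, has the same integral as β, and is supported in 1/8 ≤ |s| ≤ 1/4.

The iterates ψ^i, 0 ≤ i ≤ M, also have complexity ≤ (KM)^C. To see this, apply Lemma 1(b) in ℓ^∞ to the system z_i = ψ(z_{i−1}), z₀ = s, whose linearization has an inverse of norm ≤ eM. By the chain rule and Lemma 1(d), each (ψ^i)′ is (KM)^C-tame and at most e.

From now on B is large and **K = (log B)^{1/C₀}**, so that Λ = B in Lemma 4.

**Lemma 5.** Let σ ≤ 1/B, n_i = n₀ + iq and W_i = [n_i,n_{i+1}]. Assume one of the following.

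* (I) κ = 1 and M = ⌈B⌉. The floors J_k(σ), n_{−M} ≤ k ≤ n_{M+1}, are disjoint, and 𝒯 is their union. Each W_i with |i| ≤ M is a (σ,2B,τ)-gate.
* (II) qα ≡ σδ mod 1, κ = |δ| ≤ 1/B and M = ⌊κ^{−1/2}⌋. The floors J_k(σ), n₀ ≤ k < n₁, are disjoint, and 𝒯 is their union together with J_{n₁}(σ). The interval W₀ is a (σ,2B,τ)-gate.

Assume also that h′ is 1/(Bσ)-tame on 𝒯. Then there are a surgery in 𝒯 and a number 0 < w ≤ e^{−2M}, depending only on B and κ, with the following properties.

(a) τ⁻²(F_{h̃} − F_h) has complexity ≤ σ^{−C}.

(b) On 𝒯, h̃′ is (σ^{−C}/κ)-tame and h̃′ ≥ wh′/(2K).

(c) We have ũ_k = (1+O(1/K))wu_k for k ∈ W₀, and

$$\tilde R[W_i]=(1+O(1/K))\,w^{-2}K^{1-2|i|}R[W_i]\qquad(0<|i|\le M).$$

(d) For an absolute constant C₂ ≥ 2, the interval [n_{−M},n_{M+1}] is a (κσ^{C₂}, 4B, 2wτ)-gate for h̃. Its floors at this scale lie in 𝒯.

*Proof.* In case (I), use the open chain with nodes n_i, −M ≤ i ≤ M+1, and maps

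$$\xi_i=\psi_{K,M}^{\,M+1/2-|i-1/2|}.$$

Put w = K^{−M}. Consecutive maps differ by ψ^{±1} or the identity, so Lemma 3(c) gives (a). We have ξ_i′ ≥ w and ξ_i′(0) = wK^{|i−1/2|−1/2}. Lemma 3(a,b), with η = 1/B, gives (b) and (c).

In case (II), take P and Q for the gate W₀, and put

$$H(s_-,s,s_+)=\frac{P(s,s_+-\delta)-Q(s_-,s-\delta)}{\partial_tP(0,-\delta)} .$$

By (4), the denominator is comparable to σ/(u_{n₀}R[W₀]) ≤ 2Bτ², and H has complexity ≤ C ≤ K. Since x′_{n₁}(−δ) = x′_{n₀}(0), identity (5) gives ∂₁H(0) = ∂₃H(0) = 1.

Take ξ from Lemma 4(b), and use the closed chain with nodes n₀, n₁ and maps ξ, ξ⁺. The two terms in (8) add up to

$$\partial_tP(0,-\delta)\,H(G^{-1}(s),s,G(s))\quad\text{at }x_{n_0}(s).$$

This vanishes for |s| > 1+|δ|, so Lemma 4(b) gives (a). Lemma 3(a,b) and (9) give (b).

For k ∈ W_i, the point kα is the point of the floor J_{k−iq}(σ) with coordinate s = iδ. So (6), (7) and (9) give (c); here we use R[W_i] = (1+O(1/B))R[W₀]. Also w ≤ K^{−M}/κ ≤ 4M²K^{−M} ≤ e^{−2M}.

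In both cases wK^M ≥ 1, so (6) gives h̃′ ≥ 1/(4B) at n_{−M}α and n_{M+1}α. Together with (b) and (c), this proves (d). ∎

## 6. The inductive step

A *stage* with parameters (B,ρ,τ), where 1/B ≤ ρ ≤ 1 and 0 < τ ≤ 1, consists of a hull h and three (ρ,B,τ)-gates [a_i,b_i] such that:

* h′ is B-tame on ℝ;
* a₁ < b₁ < a₂ < b₂ < a₃ < b₃;
* the floors J_k(ρ), a₁ ≤ k ≤ b₃, are disjoint.

A stage has *minimal type* if 0 is a neck of the middle gate and min h′ ≥ τ/B. We then put D = R[a₂,b₂]/R₀. Thus 1/D is the share of the middle gate's resistance carried by the single step from 0 to α.

A stage has *Denjoy type*, with respect to an interval I, if b₁ < 0 < a₂ and I ⊂ h([−ρ/2,ρ/2]).

The secant slopes of g_h at h(0) are

$$m_h(t)=\frac{h(\alpha+t)-h(\alpha)}{h(t)-h(0)} .$$

**Proposition 6.** If B exceeds an absolute constant, a stage of either type is followed by a stage h̃ of the same type, with the same I in the Denjoy case, such that

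$$\tilde B\ge B^2,\qquad \tilde\rho\le1/B,\qquad \tilde\tau\le\exp(-\tilde B^{c}),$$

and τ⁻²(F_{h̃} − F_h) has complexity ≤ B^C.

For minimal type we also have D̃ ≤ (1+C/K)D. In that case there are an intermediate hull ĥ and numbers σ ≥ 1/B̃ and t ∈ [Bσ,1/B] with the following properties:

* ĥ = h∘Ψ₁ and h̃ = ĥ∘Ψ₂, where |Ψ₁ − id| ≤ 1/B and |Ψ₂ − id| ≤ 4σ;
* ĥ′ is 1/(Bσ)-tame on ℝ;
* the secant slopes of ĥ satisfy

$$\frac{m_{\hat h}(t)}{m_{\hat h}(-t)}\ge1+\frac1{3D}-O(1/B).\tag{12}$$

*Proof.*

**Arithmetic.** We use a large absolute constant C₁, fixed below, and put L = 7C₁+1.

*Case I: ‖kα‖ ≥ B^{−L} for all 0 < k ≤ B⁶.* Put Δ = B^{−L}. By Dirichlet's theorem, choose 1 ≤ q ≤ B⁴ with ‖qα‖ ≤ B⁻⁴.

*Case II: otherwise.* Let q ≤ B⁶ be the least positive integer with ‖qα‖ < B^{−L}, and put Δ = B⁻⁷. The integer nearest to qα is coprime to q. Hence ‖kα‖ ≥ 1/q − B^{−L} ≥ Δ for 0 < k < q.

In both cases ‖qα‖ < 4ρ, so q > b₃ − a₁. Put

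$$\sigma=\Delta^{C_1},\qquad n_i=a_1+iq,\qquad W_i=[n_i,n_{i+1}].$$

In Case II we have qα ≡ σδ with |δ| ≤ 1/B, by the choice of L. Define κ and M as in the corresponding case of Lemma 5. Put N = 3M in Case I and N = ⌈5/κ⌉ in Case II.

For j = −1,0,1,2, let 𝒯_j be the set 𝒯 of Lemma 5 with n_{jN} in place of n₀. We use the following facts about the indices −N−M ≤ i ≤ 2N+M+1 and the times k between the corresponding nodes.

* ‖iqα‖ ≤ B⁻².
* The points kα are at least κσ apart.
* The four sets 𝒯_j are disjoint, and 𝒯₀ contains J_k(σ) for a₁ ≤ k ≤ b₃.

In Case I these hold because |i| ≤ B² and the whole time range is shorter than B⁶. In Case II the points are kα + iσδ with a₁ ≤ k < a₁+q. They form q arithmetic progressions of step κσ, each within 20σ of one of q points that are Δ-separated. The set 𝒯_j is the translate of 𝒯₀ by jNσδ, and Nκ ≥ 5.

For each type we first make a preparatory surgery h → ĥ. It will satisfy ĥ = h on J_{a₁}(ρ), and ĥ′ ≤ Ch′ on the floors J_k(ρ) of the third gate. Since h′ is B-tame and ‖iqα‖ ≤ B⁻², this implies

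$$\hat h'(n_i\alpha)\ge\frac1{2B},\quad\text{and each }W_i\text{ contains a neck for }\hat h\text{ of size at most }C\tau.\tag{13}$$

So Lemma 5, with Cτ in place of τ, applies in every 𝒯_j on which ĥ′ is 1/(Bσ)-tame. Surgeries in different 𝒯_j do not affect one another. Three of them produce the three new gates, and we put

$$\tilde\rho=\kappa\sigma^{C_2},\qquad \tilde\tau=Cw\tau,\qquad \tilde B=(\kappa\sigma)^{-C_3}$$

with C₃ large. The new floors are disjoint because ρ̃ ≤ κσ/4. In both cases B̃ ≤ M^C and τ̃ ≤ e^{−M}. This gives the stated inequalities between the parameters. Since σ ≥ B^{−C}, Lemma 5(a) gives the required bound on the change of F in these three surgeries.

**Minimal type.** Put σ₀ = Δ/100. The intervals [a₁,a₂], [a₂,b₂] and [b₂,b₃] are (σ₀,B,τ)-gates, and Lemma 2 applies to them with η = 1/B.

Let ψ = ψ_{B⁹,1}. Fix χ ∈ 𝒟, supported in [1/4,1], with χ(1/2) = 3/4 and with χ^{±1} of complexity ≤ C on (−2,2). Obtain ĥ from the open chain at scale σ₀ with

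$$\text{nodes }\ a_1,\ a_2,\ b_2,\ b_3\qquad\text{and maps }\ \mathrm{id},\ \psi,\ \chi\circ\psi,\ \mathrm{id}.$$

By Lemma 3, the change of F has the required bound, and cB⁻⁹h′ ≤ ĥ′ ≤ Ch′. Moreover ĥ′ is Δ^{−C}-tame on ℝ, with C independent of C₁ and L. For large C₁ it is therefore 1/(Bσ)-tame, and t = σ₀/2 satisfies t ≥ Bσ.

For k = 0,1, formula (3) gives S_k(1/2,3/4) = 1/2 + p_k/4 + O(1/B). We also have S_k(0,0) = 0 and S_k(−1/2,−1/2) = −1/2. Hence

$$\frac{m_{\hat h}(t)}{m_{\hat h}(-t)}=(1+O(1/B))\,\frac{2+p_1}{2+p_0}.$$

Since p₁ − p₀ = 1/D, this proves (12).

Next we estimate resistances. Before the surgery, every R_k satisfies R_k ≤ B²τ⁻² ≤ B²R₀. The surgery multiplies each resistance in [a₂,b₂] by exactly B¹⁸. By (7), it multiplies R[a₁,a₂] and R[b₂,b₃] by at most 2B⁹. It does not change R[b₃,a₁+q]. As q ≤ B⁶, we get$$\hat R[W_0]\le(D+2/B)\,\hat R_0 .$$

We also have R̂[W_i] ≤ 2R̂[W₀] for 0 < |i| ≤ M. In Case I this holds because those intervals are unchanged and have resistance at most B⁸R₀. In Case II it follows from the tameness of ĥ′.

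Now apply Lemma 5 in 𝒯₋₁, 𝒯₀ and 𝒯₁. By (b), h̃′ is B̃-tame and min h̃′ ≥ cwτ/(KB¹⁰) ≥ τ̃/B̃. By (c), 0 is a neck of the new middle gate, and

$$\tilde D\le(1+O(1/K))\,(D+2/B)\Big(1+4\sum_{i\ge1}K^{1-2i}\Big)\le(1+C/K)\,D .$$

**Denjoy type.** Define ε by ερ = σ^{C₂}/2. Fix an even bump β supported in (−1,1), with 0 ≤ β ≤ 3/4 and integral 1. Define ψ ∈ 𝒟 by

$$\psi'(s)=1-\beta(s)+\varepsilon^{-1}\beta(s/\varepsilon).$$

Then ψ([−ε,ε]) ⊃ [−1/2,1/2], and ψ^{±1} have complexity ≤ σ^{−C}. Outside [−ε,ε], ψ′ is C-tame and at most 1.

Obtain ĥ from the open chain at scale ρ with

$$\text{nodes }\ a_1,\ b_1,\ a_2,\ b_2\qquad\text{and maps }\ \mathrm{id},\ \psi,\ \psi,\ \mathrm{id}.$$

The third gate is untouched, and the change of F has the required bound by Lemma 3(c). Since b₁ < 0 < a₂,

$$I\subset\hat h\big([-\sigma^{C_2}/2,\ \sigma^{C_2}/2]\big).\tag{14}$$

By Lemma 3(b), ĥ′ is σ^{−C}-tame on ℝ. Outside the set

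$$\bigcup_{a_1\le k\le b_2}\big(k\alpha+[-\varepsilon\rho,\varepsilon\rho]\big)\subset\mathcal T_0$$

it is even B^C-tame, with C independent of ε, C₁ and L. For large C₁ it is therefore 1/(Bσ)-tame on 𝒯₋₁, 𝒯₁ and 𝒯₂. This is the last condition on C₁.

Apply Lemma 5 in these three sets. Time 0 lies between the first two new gates. In Case I we have ρ̃ = σ^{C₂}, and (14) finishes the step.

In Case II we make one more surgery, inside 𝒯₀. Take ξ from Lemma 4(a), and use the closed chain at scale σ with

$$\text{nodes }\ a_1,\ a_3,\ b_3,\ a_1+q\qquad\text{and maps }\ \xi,\ \xi,\ \xi^+,\ \xi^+ .$$

The only nontrivial transition is G − δ, across the untouched third gate. Lemmas 3(c) and 4(a) therefore bound the change of F as required, independently of δ. By Lemma 3(b), the final derivative h̃′ is B̃-tame. For |θ| ≤ κσ/8 we have h̃(θ) = ĥ(θ/κ). So (14) gives I ⊂ h̃([−ρ̃/2,ρ̃/2]). ∎

## 7. Proofs of the theorems

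### 7.1 The first stage

For Theorems 1 and 2 alone one may start with h = id, τ = 1, three gates of length one, and ρ = 1/B with B large. To obtain the smallness in the Addendum, we start instead from a pendulum.

Fix r < 2γ+1, and choose 0 < ν < 1 with r < 2γ(1−ν)+1. Take a reduced fraction p/q, with q large, such that d = |α − p/q| satisfies qd ≤ q^{−γ}. Put

$$\lambda=(qd)^{1-\nu},\qquad T=\frac1{4qd}.$$

Let X solve

$$X'=\lambda\sqrt{\sin^2\pi X+\varepsilon^2},\qquad X(0)=0,$$

with ε ∈ (0,1) chosen so that X(t+T) = X(t)+1. This requires

$$\int_0^1\frac{dx}{\sqrt{\sin^2\pi x+\varepsilon^2}}=\lambda T=\tfrac14(qd)^{-\nu}.$$

The integral tends to infinity as ε → 0 and is at most C(1+log(1/ε)). So ε exists for large q, and ε ≤ Ce^{−cλT}. Define the hull h₀(θ) = X(θ/d)/(4q). It commutes with the translation by 1/(4q), so

$$F_{h_0}(h_0(\theta))-2h_0(\theta)=\frac{X(t+1)+X(t-1)-2X(t)}{4q},\qquad t=\theta/d .$$

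Let Y(t;x,v) solve Y″ = (π/2) sin 2πY with initial position x and velocity v. The function

$$\lambda^{-2}\big(Y(\lambda;x,v)+Y(-\lambda;x,v)-2x\big)$$

is real-analytic in (λ,x,v) and periodic in x. By time reversal it is even in v, so it is real-analytic in (λ,x,v²). Now X(t±1) = Y(±λ;x,v) with x = X(t) and v² = sin²πx + ε². After this substitution, all x-derivatives are bounded uniformly in λ, ε ∈ [0,1]. Thus F_{h₀} is real-analytic and

$$\|F_{h_0}-2\,\mathrm{id}\|_{C^r}\le C(r)\,\lambda^2q^{r-1}\longrightarrow0\qquad(q\to\infty),\tag{15}$$

by interpolation if r is not an integer.

We check that h₀ is a stage. The function u = X′ satisfies |u′| ≤ πu and u″ = π²λ² cos(2πX)u. The coefficient in this linear equation extends holomorphically and boundedly to a strip of absolute width. By Cauchy's estimates u is C-tame, so h₀′ is (C/d)-tame. Also h₀′(kα) = TX′(k).

Take B = d⁻², ρ = 1/B and τ = e^πλTε, and the three intervals

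$$\big[\lfloor(j-\tfrac12)T\rfloor+1,\ \lfloor(j+\tfrac12)T\rfloor-1\big],\qquad j=-1,0,1 .$$

At their ends h₀′ ≥ e^{−2π}λT ≥ 1. They have necks at ⌊jT⌋, and min h₀′ = λTε.

For 0 < k ≤ 3T we have kd ≤ 3/(4q). Hence ‖kα‖ ≥ 1/(4q) if q does not divide k, and ‖kα‖ = kd otherwise. So the floors are disjoint, and we have a stage of minimal type.

Replacing h₀(θ) by h₀(θ+⌊−T/2⌋α) shifts the indices and leaves F_{h₀} unchanged. This gives a stage of Denjoy type, with I the image of [−ρ/2,ρ/2].

Finally B ≤ (qd)⁻⁴. So as q → ∞, τ tends to zero faster than every power of 1/B.

### 7.2 Convergence of the twist maps

Iterate Proposition 6, obtaining stages h_j with parameters (B_j,ρ_j,τ_j). For every n ≥ 0,

$$\|D^n(F_{h_{j+1}}-F_{h_j})\|\le\tau_j^2B_j^{C(n+1)}n!^2 .$$

For j ≥ 1 we have τ_j ≤ exp(−B_j^c), and

$$\sup_{B\ge1}e^{-B^c}B^{C(n+1)}\le (C')^{n+1}n!^{C'}$$

for an absolute constant C′. Since Στ_j < ∞, the maps F_{h_j} converge in C^∞ to a map F, and φ = F − 2 id lies in a Gevrey class of absolute order.

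As q → ∞ in §7.1, the sum of all the increments tends to zero in every C^n. With (15), this proves the Addendum, once the invariant circles are constructed.

### 7.3 Proof of Theorem 1

Use stages of minimal type. Since log B_j ≥ 2^j log B₀, the series Σ1/K_j converges. So the numbers D_j are bounded by some D_∞.

All the reparametrizations made after ĥ_j together move points by at most 4σ_j + Σ_{i>j}5/B_i ≤ 14σ_j. Therefore

$$\hat h_j(\theta-14\sigma_j)\le h_i(\theta)\le\hat h_j(\theta+14\sigma_j)\qquad(i>j).$$

Since ĥ_j′ is 1/(B_jσ_j)-tame, the two outer terms differ by at most Cσ_jĥ_j′(θ). Tameness also gives |ĥ_j(E)| ≥ cB_jσ_jĥ_j′(θ) for every interval E of length at least B_jσ_j with an endpoint at θ.

Taking |E| = 1 shows that the h_i converge uniformly to a continuous nondecreasing map h. For general E we obtain

$$|h(E)|=(1+O(1/B_j))\,|\hat h_j(E)|\qquad\text{whenever }|E|\ge B_j\sigma_j .\tag{16}$$

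Since B_jσ_j → 0, h is strictly increasing.

Put g(x) = h(h⁻¹(x)+α). Passing to the limit in (1) gives g + g⁻¹ = F. So the graph Γ of g − id is invariant under f_φ, and the dynamics on it is conjugate to the rotation by α.

By (12) and (16), along the sequence t_j → 0 we have

$$\liminf_{j\to\infty}\frac{m_h(t_j)}{m_h(-t_j)}\ge1+\frac1{3D_\infty}>1 .$$

If g were differentiable at h(0), its derivative there would be positive, because g is bi-Lipschitz. Both secant slopes would tend to this derivative, and their ratio would tend to 1. So g is not differentiable at h(0).

Finally, g is differentiable at x if and only if g⁻¹ is differentiable at g(x). Since g = F − g⁻¹, this holds if and only if g is differentiable at g(x). Non-differentiability therefore holds along the whole orbit of h(0), which is dense. ∎

### 7.4 Proof of Theorem 2

Use stages of Denjoy type, and put g_j = g_{h_j}. The derivatives F′_{h_j} are uniformly bounded, so the maps g_j^{±1} are uniformly Lipschitz. Also |g_j − id − α| ≤ 1. A subsequence of the g_j therefore converges uniformly to a bi-Lipschitz lift g with rotation number α and g + g⁻¹ = F. The graph of g − id is invariant under f_φ.

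The fixed interval I lies in h_j([−ρ_j/2,ρ_j/2]) for every j, and ρ_j → 0. For each n ≠ 0, the intervals g_jⁿ(I) and I are therefore disjoint modulo 1 as soon as ρ_j < ‖nα‖. In the limit, gⁿ(I) and I have disjoint interiors modulo 1. So the interior of I is a wandering interval. ∎
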